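\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem*{conjI}{Conjecture \ref{conj}}
\newtheorem*{thmI}{Theorem \ref{thm:main}}
\newtheorem*{corI}{Corollary \ref{cor:proj}}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cH}{\mathcal H}
\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\varepsilon}

\title{On Yang's RC-positivity conjecture}
\author{Claude}
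\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a holomorphic vector bundle on a compact complex manifold of dimension at least three is RC-positive if and only if its dual is not pseudo-effective. In these dimensions, and for every rank, this confirms a conjecture of X.~Yang, the analogue for RC-positivity of the Griffiths conjecture. In particular, weak RC-positivity implies RC-positivity on projective manifolds, and the Andreotti--Grauert vanishing theorem for vector bundles has a converse in top degree. The case of surfaces remains open.
\end{abstract}

\maketitle

\section*{Introduction}

The purpose of this note is to decide which holomorphic vector bundles carry a Hermitian metric whose curvature is positive, on each vector of the bundle, in at least one direction of the base. The maximum principle gives an obstruction. We show that there is no other one when the base has dimension at least three.

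\medskip

Let $E$ be a holomorphic vector bundle of rank $r$ on a compact complex manifold $X$ of dimension $n$. A Hermitian metric $h$ on $E$ is \emph{RC-positive} if, for every $x\in X$ and every non-zero $\xi\in E_x$, there is $v\in T_xX$ with
$$R^h(v,\bar v,\xi,\bar\xi)>0,$$
where $R^h$ is the Chern curvature. The bundle is RC-positive if it has such a metric. X.~Yang introduced this notion in \cite{Y1}, to prove that compact K\"ahler manifolds of positive holomorphic sectional curvature are rationally connected. If $E$ is RC-positive, then $E^*$ is not \emph{pseudo-effective}, by which we mean that the tautological line bundle $\cO_{E^*}(1)$ is not pseudo-effective. For projective $X$, Yang proposed the converse, together with its variant for Finsler metrics, in \cite[\S7]{Y1}.

\begin{conjI}[Yang]
If $E^*$ is not pseudo-effective, then $E$ is RC-positive.
\end{conjI}

As in the Griffiths conjecture, one has to produce a Hermitian metric on $E$ out of information on a tautological line bundle. For $n=1$ the two conjectures coincide, and they hold by \cite{Um,CF}. For $r=1$ the statement is a theorem of Yang \cite{Y2}, based on \cite{Ga,La}. It solves the top-degree case of the problem of Demailly, Peternell and Schneider \cite{DPS} on the converse of the Andreotti--Grauert theorem; in other degrees that converse can fail \cite{Ot}.

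In higher rank, the closest result we know is due to Li, Zhang and Zhang \cite{LZZ}: a bundle has a metric of positive mean curvature exactly when its minimal slope is positive. For such a metric, $v$ can be chosen independently of $\xi$. This \emph{uniform} RC-positivity is studied further in \cite{Wu,QSZ}. It forces $\det E$ to be RC-positive, which the hypothesis of the conjecture does not imply. So the direction $v$ must really depend on $\xi$. We prove the following, with no projectivity or K\"ahler assumption.

\begin{thmI}
Let $X$ be a compact complex manifold of dimension $n\geq3$. A holomorphic vector bundle $E$ on $X$ is RC-positive if and only if $E^*$ is not pseudo-effective.
\end{thmI}

Following Yang, call $E$ \emph{weakly RC-positive} if $\cO_E(1)$ has a smooth metric whose curvature is positive on the fibres of $\PP(E)\to X$ and has at least $r$ positive eigenvalues at each point.

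\begin{corI}
Let $X$ be projective of dimension $n\geq3$. The following are equivalent.
\begin{enumerate}
\item $E$ is RC-positive.
\item $E$ is weakly RC-positive.
\item $\cO_E(1)$ has a smooth metric whose curvature has at least $r$ positive eigenvalues at each point.
\item For every line bundle $F$, one has $H^n(X,S^kE\otimes F)=0$ for $k\gg0$.
\item $E^*$ is not pseudo-effective.
\end{enumerate}
\end{corI}

For instance, the tangent and cotangent bundles of a strict Calabi--Yau threefold are both RC-positive, and so is the cotangent bundle of a cubic threefold.

\medskip

Our starting point is the work of Angella, Calamai and Spotti on the Chern--Yamabe problem \cite{ACS}. They fix a conformal class, attach to it a global invariant, the Gauduchon degree, and turn its sign into a pointwise sign of the curvature by solving a linear equation for the Chern Laplacian. We apply this scheme to conformal classes $\{e^{-\varphi}h\}$ of bundle metrics. Their linear equation makes the metric RC-positive outside a small ball. The Perron method then shows that either the class contains an RC-positive metric, or there is a quasi-plurisubharmonic function obstructing it.

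The main work is to build a conformal class with no obstruction. By the theorem of Poletsky and Rosay, the hypothesis provides an analytic disc adapted to each single vector of $E$. To treat all the vectors at once, we use the Fubini--Study metric of $T_{\PP^2}\otimes\cO(-2)$, for which the good direction is the vector itself. Each copy of this model lengthens one direction of the bundle, at a bounded cost for the obstruction. After $r-1$ steps only one short direction is left, and a single disc suffices. We change the metric only near families of discs parametrized by Cantor sets. These families are large enough to detect plurisubharmonic functions. For $n\geq3$, they are also small enough to be removable and pairwise disjoint.

\medskip

Section \ref{sec:prel} fixes the notation. Section \ref{sec:conf} studies the problem in one conformal class, and Section \ref{sec:discs} provides the analytic discs. The main theorem is proved in Section \ref{sec:main}. Section \ref{sec:surf} contains examples and what we can say about surfaces. Two elementary estimates are deferred to Appendix \ref{app}.

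\section{Preliminaries and notation}\label{sec:prel}

Manifolds are connected and metrics are smooth. We write $\D$ for the unit disc. A \emph{disc} is a holomorphic map defined near $\overline\D$. The Levi form of $\varphi$ is denoted by $\cL\varphi$, and the Hausdorff measure by $\cH^d$.

\subsection{Curvature}
For $0\neq\xi\in E_x$, consider the Hermitian form on $T_xX$
$$\Theta_h(\xi)(v):=R^h(v,\bar v,\xi,\bar\xi)/|\xi|^2_h .$$
Thus $h$ is RC-positive at $x$ if each $\Theta_h(\xi)$ has a positive eigenvalue. This is an open condition. The metric is \emph{Griffiths semipositive} if all the $\Theta_h(\xi)$ are semipositive. Under conformal changes,
\begin{equation}\label{eq:conf}
\Theta_{e^{-\varphi}h}(\xi)=\Theta_h(\xi)+\cL\varphi .
\end{equation}
If $\xi(t)$ is a holomorphic arc in $E\setminus0$ whose projection has velocity $v$ at $t=0$, then
\begin{equation}\label{eq:arc}
\partial_t\partial_{\bar t}\big|_{t=0}\log|\xi(t)|_h^2\geq-\Theta_h(\xi(0))(v).
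\end{equation}
Given $\xi(0)$ and $v$, equality holds for a suitable arc.

\subsection{Pseudo-effectivity}
We denote by $\PP(E)$ the bundle of hyperplanes, so that $\cO_E(k)$ has direct image $S^kE$. The complement of the zero section in $\cO_{E^*}(-1)$ is $E\setminus0$. Hence $E^*$ is pseudo-effective if and only if there is a plurisubharmonic (psh) function $V\not\equiv-\infty$ on $E\setminus0$ with
\begin{equation}\label{eq:hom}
V(c\xi)=V(\xi)+\log|c|^2\qquad(c\in\C^*).
\end{equation}

\subsection{Chern Laplacian}
Let $n\geq2$, and let $\eta$ be a Gauduchon metric on $X$ \cite{Ga}. The Chern Laplacian is $\Delta^{Ch}\varphi=-2\,\mathrm{tr}_\eta\cL\varphi$. The equation $\Delta^{Ch}\varphi=f$ has a smooth solution whenever $f$ is smooth and $\int_Xf\eta^n=0$; see the proof of \cite[Theorem 3.1]{ACS}.

\subsection{Plurisubharmonic functions}
We use the standard compactness properties of quasi-psh functions \cite{GZ}. These include the Hartogs lemma: if psh functions $u_\nu$ converge to $u$ in $L^1_{loc}$, then $\limsup\max_Au_\nu\leq\max_Au$ for $A$ compact. We also use Shiffman's theorem \cite{Sh}: a psh function on the complement of a closed set $K$ with $\cH^{2n-2}(K)=0$ extends to a psh function across $K$.

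Fix $\lambda\in(0,1/4)$. Let $T=\{\sum_{i\geq0}\epsilon_i\lambda^i:\epsilon_i\in\{0,1\}\}\subset\C$, and let $\mu_0$ be the probability measure on $T$ for which the digits are independent and equidistributed. A \emph{Cantor measure} in a coordinate chart is the image of $\mu_0^{\otimes n}$ under a map $y\mapsto y_0+sy$, with $s>0$. The following is proved in Appendix \ref{app}.

\begin{lem}\label{lem:cantor}
Let $\mu$ be a Cantor measure. If psh functions $u_\nu$ converge in $L^1$ to a psh function $u$ on a neighbourhood of $\operatorname{supp}\mu$, then $\int u\,d\mu$ is finite and $\int u_\nu\,d\mu\to\int u\,d\mu$.
\end{lem}

\section{The problem in a conformal class}\label{sec:conf}

\subsection{Yang's conjecture}
We state the conjecture for any compact $X$.

\begin{conj}[{\cite[\S7]{Y1}, for $X$ projective}]\label{conj}
If $E^*$ is not pseudo-effective, then $E$ is RC-positive.
\end{conj}

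The converse is due to Yang. We recall the argument.

\begin{prop}\label{prop:easy}
If $E$ is RC-positive, then $E^*$ is not pseudo-effective.
\end{prop}

\begin{proof}
Let $h$ be RC-positive and let $V\not\equiv-\infty$ be psh and satisfy \eqref{eq:hom}. Then $V-\log|\cdot|_h^2$ attains its maximum at some $\xi$. By the equality case of \eqref{eq:arc}, there is an arc through $\xi$ along which $\log|\cdot|^2_h$ is strictly superharmonic. This contradicts the mean value inequality for $V$ on the arc.
\end{proof}

\subsection{Obstructions}
From now on $n\geq2$.

\begin{defi}
An \emph{obstruction} for $h$ is an upper semicontinuous function $u\colon X\to[-\infty,\infty)$, not identically $-\infty$, with the following property. If $\psi$ is smooth near $x$, the metric $e^{-\psi}h$ is RC-positive at $x$, and $u(x)>-\infty$, then $u+\psi$ does not have a local maximum at $x$.
\end{defi}

\begin{prop}\label{prop:dich}
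The conformal class of $h$ contains an RC-positive metric if and only if $h$ has no obstruction.
\end{prop}

Fix a coordinate ball $D\subset X$. Call a smooth function $\varphi$ on an open set \emph{admissible} if $e^{-\varphi}h$ is RC-positive at every point of that set outside $D\cap\{\varphi<0\}$. Subtracting a positive constant preserves admissibility. We first show that maxima can be smoothed; compare \cite{DF} for $n$-convex functions.

\begin{lem}\label{lem:max}
Let $\varphi_1,\varphi_2$ be admissible on $W$, let $\eps>0$, and assume that $\{|\varphi_1-\varphi_2|\leq\eps\}$ is compact. Then there is an admissible $\varphi\geq\max(\varphi_1,\varphi_2)-\eps/2$ on $W$, equal to $\varphi_1$ minus a positive constant where $\varphi_1-\varphi_2\geq\eps$.
\end{lem}

\begin{proof}
By Sard's theorem, choose $c_1,c_2\in[\eps/4,\eps/2]$ such that $0$ is a regular value of $f=(\varphi_1-c_1)-(\varphi_2-c_2)$. Choose $s_0\in(0,\eps/16)$ with $df\neq0$ on the compact set $N=\{|f|\leq s_0\}$. Let $\chi$ be smooth, with $\chi(t)=\max(t,0)$ for $|t|\geq1$ and $\chi''>0$ on $(-1,1)$. For $0<s<s_0$ put
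$$\varphi=\varphi_2-c_2+s\chi(f/s).$$
Only admissibility on $\{|f|<s\}$ needs a proof.

Let $O=D\cap\{\min(\varphi_1,\varphi_2)<\eps/8\}$. On $O\cap\{|f|<s\}$ we have $\varphi<\eps/8-\eps/4+2s<0$. On the compact set $N\setminus O$, both $h_i=e^{-\varphi_i}h$ are RC-positive. By \eqref{eq:conf},
$$\Theta_{e^{-\varphi}h}(\xi)=\chi'\,\Theta_{h_1}(\xi)+(1-\chi')\,\Theta_{h_2}(\xi)+s^{-1}\chi''\,|\partial f|^2,$$
where $\chi',\chi''$ are evaluated at $f/s$. By compactness, there is $\delta>0$, independent of $s$, such that the sum of the first two terms has a positive eigenvalue when $\chi'\notin[\delta,1-\delta]$. The last term is semipositive. When $\chi'\in[\delta,1-\delta]$, it has an eigenvalue of order $s^{-1}$, while the others are bounded. So $\varphi$ is admissible for small $s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dich}]
If $e^{-\varphi}h$ is RC-positive, there is no obstruction $u$, since $u+\varphi$ would attain a maximum. Conversely, assume that there is no RC-positive metric in the class. Let $\mathcal A$ be the set of admissible functions on $X$.

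The set {\bfseries $\mathcal A$ is non-empty}, by the preliminary step of \cite[Theorem 4.1]{ACS}. Indeed, take $f$ with $\int_X f\eta^n=0$ and $f=-1$ outside $D$, and solve $\Delta^{Ch}\varphi_0=f$. Subtracting a constant, we may assume $\varphi_0<0$. For large $m$, the form $\Theta_h(\xi)+m\cL\varphi_0$ has positive trace outside $D$, so $m\varphi_0\in\mathcal A$.

Put $u=\inf_{\varphi\in\mathcal A}(-\varphi)$, which is upper semicontinuous. Lemma \ref{lem:max} and compactness give the following: if $g$ is continuous and $g<-u$ on a compact set, then $g<\varphi$ on that set for some $\varphi\in\mathcal A$. In particular {\bfseries $u\not\equiv-\infty$}. Otherwise some $\varphi\in\mathcal A$ would be positive, and $e^{-\varphi}h$ would be RC-positive everywhere.

Finally, {\bfseries $u$ is an obstruction}. Suppose that $e^{-\psi}h$ is RC-positive at $x$ and that $u+\psi$ has a local maximum at $x$, of value $0$. Subtract from $\psi$ a small multiple of $|y|^2$, in coordinates centred at $x$. Then $e^{-\psi}h$ is RC-positive on a small closed ball $\overline B$ around $x$, and $u+\psi\leq-3\eps$ on $\partial B$ for some $\eps>0$. Choose $\varphi_1\in\mathcal A$ with $\varphi_1>\psi+2\eps$ on $\partial B$. Apply Lemma \ref{lem:max} on $B$ with $\varphi_2=\psi+\eps$. The result extends to an element $\varphi\in\mathcal A$ with $\varphi(x)\geq\psi(x)+\eps/2>-u(x)$, a contradiction.
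\end{proof}

\subsection{Two maximum principles}
Let $\cP(h)$ be the set of upper semicontinuous $u\not\equiv-\infty$ on $X$ such that $u+\psi$ is psh on every open set where $\psi$ is smooth and $e^{-\psi}h$ is Griffiths semipositive. In a chart one can take $\psi=A|y|^2$ with $A$ large. So these functions are uniformly quasi-psh, and $\{u\in\cP(h):\max u=0\}$ is compact in $L^1(X)$.

\begin{lem}\label{lem:leaf}
Let $u\in\cP(h)$, let $(t,y)\in\C\times\C^{n-1}$ be local coordinates, and let $\psi(t)$ be smooth. If $\Theta_{e^{-\psi}h}(\xi)(\partial_t)>0$ for all $\xi$ over $\{y=y_0\}$, then $u(t,y_0)+\psi(t)$ is subharmonic (possibly $-\infty$).
\end{lem}

\begin{proof}
Near any point of $\{y=y_0\}$, the metric $e^{-\psi-A|y-y_0|^2}h$ is Griffiths positive for large $A$.
\end{proof}

A \emph{cell} is a compact set which, in some coordinates, has the form $Z=Z_1\times\overline B$. Here $Z_1$ is the closure of an open set of $\C^{n-2}$, and $B$ is a ball in $\C^2$. Put $\partial'Z=Z_1\times\partial B$. We say that $h$ is \emph{adapted} to $Z$ if, for every $\xi\neq0$ over $Z$, there is $v\neq0$ tangent to the factor $\C^2$ with $\Theta_h(\xi)(v)\geq0$.

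\begin{exa}\label{ex:model}
Let $q$ be a constant positive Hermitian form on $\C^r$, and let $e_1,e_2$ be linear forms. On the trivial bundle over $\C^{n-2}\times\C^2$ consider
$$|\xi|^2_p=q(\xi)+|w_1e_2(\xi)-w_2e_1(\xi)|^2,\qquad(w_1,w_2)\in\C^2 .$$
For fixed $\xi$, this is constant in the direction $v=(e_1(\xi),e_2(\xi))$, and in every direction if that vector vanishes. By \eqref{eq:arc}, $p$ is adapted to all cells $Z_1\times\overline B$. For $r=2$ and the standard data, $p$ is the Fubini--Study metric of $T_{\PP^2}\otimes\cO(-2)$.
\end{exa}

For a finite family $\cZ$ of cells, put
$$\cU(h,\cZ):=\Big\{u\in\cP(h):\ \sup_{\operatorname{int}Z}u\leq\max_{\partial'Z}u\ \text{ for all }Z\in\cZ\Big\}.$$

\begin{lem}\label{lem:U}
If $h$ is adapted to all the cells of $\cZ$, then every obstruction $u$ for $h$ belongs to $\cU(h,\cZ)$.
\end{lem}

\begin{proof}
Let $e^{-\psi}h$ be Griffiths semipositive, and let $g$ be a smooth function such that $u+\psi-g$ has a finite local maximum at $x$. If $\cL g$ had a negative eigenvalue at $x$, then $e^{-(\psi-g)}h$ would be RC-positive at $x$, which is excluded. So $u+\psi$ is psh in the viscosity sense, hence psh \cite{HL}. Thus $u\in\cP(h)$.

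Let $(y_0,w_0)\in\operatorname{int}Z$ with $u(y_0,w_0)>-\infty$, and put $\psi=\eps|w|^2-A|y-y_0|^2$. By \eqref{eq:conf}, $e^{-\psi}h$ is RC-positive on $Z$. So the maximum of $u+\psi$ over $Z$ is not attained in the interior. For large $A$ it is not attained over $\partial Z_1$ either. It is therefore attained on $\partial'Z$, and we let $\eps\to0$.
\end{proof}

\subsection{Thin sets}
The next lemma says that Cantor measures detect maxima.

\begin{lem}\label{lem:norm}
Let $\Sigma\subset X$ be compact and non-empty, covered by open sets $O_\alpha$ with holomorphic coordinates. There are finitely many Cantor measures $\mu_j$, each supported in one $O_\alpha$, such that
$$\max_\Sigma u\leq I(u)+1\quad\text{for all }u\in\cP(h),\qquad\text{where }I(u):=\max_j\int u\,d\mu_j .$$
This remains true after small independent translations of the $\mu_j$.
\end{lem}

\begin{proof}
We may normalize $\max_Xu=0$. Fix such a function $u_0$, and let $x\in\Sigma$ be a maximum point of $u_0|_\Sigma$. Suppose that $u_0(x)$ is finite. By upper semicontinuity and the mean value inequality, the mean of $|u_0-u_0(x)|$ on small balls centred at $x$ tends to $0$. Averaging over the translates by $y_0\in B(x,s)$, with $s$ small, we find a Cantor measure $\mu$ near $x$ with $\max_\Sigma u_0<\int u_0\,d\mu+1$. If $u_0(x)=-\infty$, any Cantor measure satisfies this inequality.

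By the Hartogs lemma and Lemma \ref{lem:cantor}, the inequality persists for $u$ close to $u_0$ in $L^1$ and for small translates of $\mu$. We conclude by compactness.
\end{proof}

On the other hand, changing the metric near a thin set has no effect in the limit.

\begin{lem}\label{lem:limit}
Let $K\subset X$ be compact, disjoint from the cells of $\cZ$, with $\cH^{2n-2}(K)=0$. Let $h^\nu$ be metrics which agree with $h$ outside neighbourhoods shrinking to $K$, and let $u_\nu\in\cU(h^\nu,\cZ)$. After adding constants and passing to a subsequence, $u_\nu$ converges in $L^1_{loc}(X\setminus K)$ to some $u\in\cU(h,\cZ)$.
\end{lem}

\begin{proof}
In a chart, almost every complex line through a given point $y$ misses $K\setminus\{y\}$, since the radial projection of $K\setminus\{y\}$ is a null set of $\PP^{n-1}$. So each $y\in K$ is the centre of an affine disc whose boundary misses $K$. Every $x\notin K$ close to $y$ is then the centre of a nearby affine disc which misses $K$ entirely.

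Covering $K$ by finitely many such neighbourhoods, we obtain a compact set $M\subset X\setminus K$ with the following property. Every $x\in X\setminus K$ either lies in $\operatorname{int}M$, or is the centre of an affine disc in $X\setminus K$ with boundary in $\operatorname{int}M$. The discs lie in finitely many fixed charts.

Normalize $\max_Mu_\nu=0$. The maximum principle on these discs gives a constant $C$ such that $u_\nu\leq C$ on any compact subset of $X\setminus K$, for $\nu$ large. As $X\setminus K$ is connected, a subsequence converges in $L^1_{loc}(X\setminus K)$ to a quasi-psh function $u$. By Shiffman's theorem, $u$ extends to an element of $\cP(h)$. Finally, for $Z\in\cZ$,
$$\sup_{\operatorname{int}Z}u\leq\liminf_\nu\sup_{\operatorname{int}Z}u_\nu\leq\limsup_\nu\max_{\partial'Z}u_\nu\leq\max_{\partial'Z}u. \qedhere$$
\end{proof}

\section{Analytic discs}\label{sec:discs}

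In this section $n\geq3$. We fix a metric $h_0$ on $E$ and a number $G>0$.

\begin{defi}
Let $x\in X$, and let $q$ be a positive Hermitian form on $E_x$. An \emph{escape disc} for $(x,q)$ is an embedded disc $f$ in $X$ with $f(0)=x$, together with a holomorphic frame $\Phi(t)\colon\C^r\to E_{f(t)}$ near $\overline\D$, such that
$$\Phi^*h_0<\mathrm{Id}\ \text{ on }\partial\D,\qquad\Phi(0)^*q>e^G\,\mathrm{Id}.$$
\end{defi}

By \cite{Roy}, an embedded disc has a neighbourhood with coordinates $(t,y)\in(1+\eps)\D\times B$, where $B\subset\C^{n-1}$ is a ball, in which $f(t)=(t,0)$. We call it a \emph{tube}. The bundle is trivial on the tube, and we extend $\Phi$ to it. The inequalities in the definition are open, which has two consequences.
\begin{itemize}
\item[(E1)] Small translates of $f$ in the tube are escape discs for all the pairs close to $(x,q)$.
\item[(E2)] Let $\cH^{2n-2}(K)=0$. For almost every small $c\in\C^{n-1}$, the disc $t\mapsto(t,ct)$ is an escape disc for $(x,q)$ which meets $K$ at most at its centre. Indeed, $\{y/t:(t,y)\in K,\ t\neq0\}$ is a null set.
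\end{itemize}

The next proposition is the only place where the hypothesis on $E^*$ is used.

\begin{prop}\label{prop:discs}
Assume that $E^*$ is not pseudo-effective. There is $L\geq2$ such that $(x,q)$ has an escape disc whenever, for some line $P\subset E_x$,
$$q(\xi)\geq|\xi|^2_{h_0}+L^2\operatorname{dist}_{h_0}(\xi,P)^2\qquad\text{for all }\xi\in E_x.$$
\end{prop}

\begin{proof}
For $\xi\in E\setminus0$, let $V(\xi)$ be the infimum of the mean of $\log|\gamma|^2_{h_0}$ on $\partial\D$, over all discs $\gamma$ in $E\setminus0$ centred at $\xi$. The theorem of Poletsky and Rosay \cite{Po,Ro} states that, on any complex manifold, such an envelope of an upper semicontinuous function is psh or identically $-\infty$. Since $V$ satisfies \eqref{eq:hom}, we have $V\equiv-\infty$.

Fix $(x,P)$, and take a disc $\gamma$ centred at a unit vector of $P$ with very negative mean. Multiply it by $e^{-Q/2}$, where $Q$ is a polynomial whose real part is close to $\log|\gamma|^2_{h_0}+1$ on $\partial\D$. We obtain $|\gamma|_{h_0}<1$ on $\partial\D$ and $|\gamma(0)|^2_{h_0}>e^G$. Let $f$ be the projection of $\gamma$ to $X$. Complete $\gamma$ to a holomorphic frame $\Phi$ of $f^*E$, and scale down the other vectors so that $\Phi^*h_0<\mathrm{Id}$ on $\partial\D$.

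For large $L$, the form
$$|\Phi(0)c|^2_{h_0}+L^2\operatorname{dist}_{h_0}(\Phi(0)c,P)^2-e^G|c|^2$$
is positive definite on $\C^r$. Indeed, its middle term is semipositive with kernel the first axis, and on that axis the form is positive.

We may take $f$ embedded. The graph of $f$ has a neighbourhood in $\C\times X$ which is fibrewise biholomorphic to a product with a ball of $\C^n$, and $E$ is trivial there \cite[Chapter 3]{Fo}. Perturb $f$ in these coordinates by a generic small polynomial vanishing at $0$. Double points and critical points impose $n\geq3$ conditions on at most two parameters, so they disappear.

By (E1), the same $L$ works for all pairs near $(x,P)$. The bundle of lines in $E$ is compact, so one $L$ works for all of them.
\end{proof}

An escape disc is used through the following lemma, proved in Appendix \ref{app}.

\begin{lem}\label{lem:tube}
Let $h$ be a metric on $E$, and let $f$ be an escape disc for $(x,h(x))$ such that $h=h_0$ on $f(\partial\D)$. After shrinking $B$, there are $\sigma\in(0,1/2)$, a metric $g$ on $E$ over the tube, and a smooth function $\psi$ on $\overline\D$ such that:
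\begin{enumerate}
\item $g=h$ where $|t|\leq\sigma$ or $|t|\geq1-\sigma$;
\item $\Theta_{e^{-\psi}g}(\xi)(\partial_t)>0$ for all $\xi$ over $\overline\D\times B$;
\item $\psi>G-1$ for $|t|\leq\sigma$, and $\psi=0$ on $\partial\D$.
\end{enumerate}
\end{lem}

\section{Solution of the conjecture in dimension at least three}\label{sec:main}

\begin{thm}\label{thm:main}
Let $X$ be a compact complex manifold of dimension $n\geq3$. A holomorphic vector bundle $E$ on $X$ is RC-positive if and only if $E^*$ is not pseudo-effective.
\end{thm}

\begin{proof}
By Proposition \ref{prop:easy}, we may assume that $E^*$ is not pseudo-effective. We construct a metric with no obstruction.

\medskip

We begin with the {\bfseries choice of the constants}. Take a chart
$$U=\{|z|<r+3\}\times\{|w|<2\}\subset\C\times\C^{n-1},\qquad w=(w',w'')\in\C^2\times\C^{n-3},$$
and a trivialization of $E$ near $\overline U$. Let $h_0$ be a metric equal to the standard one, $|\xi|^2$, on $U$. For $0\leq k\leq r$, put
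$$A_k=\{k+\tfrac34\leq|z|\leq k+\tfrac54\},\qquad Y=A_r\times\{|w|\leq1\},\qquad\Gamma_0=\{|w|\leq\tfrac12\}.$$
The set $A_0\times\Gamma_0$ has interior points. By compactness, there is $C_0\geq0$ with $\max_Xu\leq\max_{A_0\times\Gamma_0}u+C_0$ for all $u\in\cP(h_0)$.

For $0\leq k<r$, fix a smooth function $\zeta_k(z)\in[0,1]$, equal to $0$ for $|z|\leq k+\frac43$ and to $1$ for $|z|\geq k+\frac53$. Choose $c_1>0$ with
\begin{equation}\label{eq:c1}
\partial_z\partial_{\bar z}\log(1-\zeta_k+b\zeta_k)<c_1\qquad\text{for all }k\text{ and all }b\in[\tfrac12,4].
\end{equation}
Put
$$c=c_1(r+1)^2,\qquad C_k=C_0+k(c+3),\qquad G=C_r+3 .$$
Only now do we take the number $L$ given by Proposition \ref{prop:discs}. It is essential that the $C_k$ do not depend on $L$. We use Cantor measures with $\lambda=(100L)^{-n}$, so that $T^{n-1}$ has upper box dimension less than $1/2$.

For $0\leq k\leq r-1$, let $\cQ_k$ be the compact set of forms
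$$|\xi|^2+\sum_{i=1}^kb_i|\ell_i(\xi)|^2,\qquad\ell_1,\dots,\ell_k\text{ orthonormal covectors},\quad L^2\leq b_i\leq4L^2 .$$
Put $\cQ_r=\cQ_{r-1}$. By Proposition \ref{prop:discs}, every pair in $Y\times\cQ_r$ has an escape disc.

\medskip

Next we state the {\bfseries inductive claim}. For $0\leq k\leq r$, there are a metric $h_k$, a finite family $\cZ_k$ of cells in $U$, a non-empty compact set $\Gamma_k\subset\{|w|<1\}$, and an open set $\Omega_k\subset X$ with the following properties, where $\Sigma_k=A_k\times\Gamma_k$.
\begin{itemize}
\item[(a)] Near $\Sigma_k$, we have $h_k=q_k(w)$, where $q_k$ is independent of $z$ and takes values in $\cQ_k$.
\item[(b)] The metric $h_k$ is adapted to the cells of $\cZ_k$, and their $w$-projections are disjoint from $\Gamma_k$.
\item[(c)] We have $h_k=h_0$ on $\Omega_k$. Every pair in $Y\times\cQ_r$ has an escape disc which misses the cells of $\cZ_k$ and has boundary in $\Omega_k$.
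\item[(d)] For all $u\in\cU(h_k,\cZ_k)$, we have $\sup_{\Omega_k}u\leq\max_{\Sigma_k}u+C_k$.
\end{itemize}
For $k=0$, take $\cZ_0=\varnothing$ and $\Omega_0=X$. Assume the claim for some $k<r$.

\medskip

We first choose a {\bfseries thin family of vertical discs}. Let $O=A'\times\Gamma'$ be an open neighbourhood of $\Sigma_k$ on which (a) holds. We take $A'\subset\{|z|<k+\frac43\}$, and $\Gamma'\subset\{|w|<1\}$ disjoint from the $w$-projections of the cells. Lemma \ref{lem:norm} gives Cantor measures $\mu_j$ in $O$ with
\begin{equation}\label{eq:norm}
\max_{\Sigma_k}u\leq I(u)+1\qquad(u\in\cP(h_k)).
\end{equation}
The $w$-projection $S_j$ of $\operatorname{supp}\mu_j$ is a translate of some $s_jT^{n-1}$. After generic small translations, the $S_j$ are pairwise disjoint. Put
$$S=\bigcup_jS_j,\qquad K=\{|z|\leq k+\tfrac52\}\times S .$$
Then $K$ misses the cells of $\cZ_k$, and $\cH^{2n-2}(K)=0$ because $n\geq3$. If $k\leq r-2$, then $K$ also misses $Y$.

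By (E2), the discs in (c) can be chosen to meet $K$ at most at their centres. By (E1) and the compactness of $Y\times\cQ_r$, we can take them in finitely many compact families. Hence their boundaries lie in an open set $\Omega_{k+1}\Subset\Omega_k\setminus K$. If $k\leq r-2$, the whole discs miss a fixed neighbourhood of $K$.

\medskip

We now {\bfseries insert the model metric}. Let $\nu$ be large, and split each $S_j$ into pieces according to the first $\nu$ digits of its coordinates. Choose a point $a$ in each piece, and put $\rho_a=2ns_j\lambda^\nu$. The piece has diameter at most $\rho_a$. Its distance from the other pieces of $S_j$ is at least $s_j\lambda^{\nu-1}/2\geq20L\rho_a$. So, for large $\nu$, the balls $B(a,10L\rho_a)$ are pairwise disjoint and contained in $\Gamma'$.

Suppose that $k\leq r-2$. Let $\ell_1,\dots,\ell_k$ be the covectors appearing in $q_k(a)$, and complete them to an orthonormal system by two covectors $e_1,e_2$. With $\tilde w=(w'-a')/\rho_a$, define
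$$p_a(w)(\xi)=q_k(a)(\xi)+|\tilde w_1e_2(\xi)-\tilde w_2e_1(\xi)|^2,$$
$$Z_a=A_{k+1}\times\{|\tilde w|\leq L,\ |w''-a''|\leq2\rho_a\}.$$
By Example \ref{ex:model}, $p_a$ is adapted to the cell $Z_a$. The last term of $p_a$ equals $|\tilde w|^2|\ell(\xi)|^2$, for a unit covector $\ell$ orthogonal to $\ell_1,\dots,\ell_k$. Hence $p_a(w)\in\cQ_{k+1}$ when $L\leq|\tilde w|\leq2L$. If instead $k=r-1$, put $p_a=q_k(a)$ and introduce no new cell.

Let $\chi_a\in[0,1]$ be a cut-off function supported in $\{|z|<k+\frac52\}\times B(a,10L\rho_a)$ and equal to $1$ on $\{|z|\leq k+\frac73\}\times B(a,5L\rho_a)$. Define
$$h^\nu=\Big(1-\sum_a\chi_a\Big)h_k+\sum_a\chi_a\big((1-\zeta_k)\,q_k(w)+\zeta_k\,p_a(w)\big).$$
On $O$ we have $\zeta_k=0$, so $h^\nu=h_k$ there. Thus $h^\nu=h_k$ outside neighbourhoods shrinking to $K\setminus O$. Near $Z_a$ we have $h^\nu=p_a$.

\medskip

We claim that, for large $\nu$, {\bfseries the previous estimate survives}:
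\begin{equation}\label{eq:surv}
\sup_{\Omega_{k+1}}u\leq I(u)+C_k+2\qquad\text{for all }u\in\cU(h^\nu,\cZ_k).
\end{equation}
Otherwise, apply Lemma \ref{lem:limit}, with the compact set $K\setminus O$, to a sequence of counterexamples $u_\nu$. Let $u\in\cU(h_k,\cZ_k)$ be the limit. The $u_\nu$ are uniformly quasi-psh on $O$, so $I(u_\nu)\to I(u)$ by Lemma \ref{lem:cantor}. The Hartogs lemma on $\overline\Omega_{k+1}$ then gives $\sup_{\Omega_k}u\geq I(u)+C_k+2$. This contradicts (d) and \eqref{eq:norm}.

Fix $\nu$ so large that \eqref{eq:surv} holds, and that moreover:
\begin{itemize}
\item $h^\nu=h_k$ on $\Omega_{k+1}$ and near the cells of $\cZ_k$;
\item the new cells miss the escape discs chosen above;
\item $\frac12q_k(s)\leq q_k(a)\leq2q_k(s)$ for all $s$ in the piece of $a$.
\end{itemize}
Put $h_{k+1}=h^\nu$, and let $\cZ_{k+1}$ consist of $\cZ_k$ and the new cells. Then (c) holds for $k+1$.

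\medskip

To complete the induction, we {\bfseries move the maximum to the next level}. Let $u\in\cU(h_{k+1},\cZ_{k+1})$, and let $s$ be in the piece of $a$. Since $|\tilde w|\leq1$ at $s$, the eigenvalues of $p_a(s)$ with respect to $q_k(s)$ lie in $[\frac12,4]$. Over the disc $\{|z|\leq k+2\}\times\{s\}$, the metric is $(1-\zeta_k)q_k(s)+\zeta_kp_a(s)$. In a constant frame it is diagonal, with entries $1-\zeta_k+b\zeta_k$. By \eqref{eq:c1} and Lemma \ref{lem:leaf}, the function $u(z,s)+c_1|z|^2$ is subharmonic. These discs cover the supports of the $\mu_j$, so
\begin{equation}\label{eq:vert}
I(u)\leq\max_{\{|z|=k+2\}\times S}u+c .
\end{equation}

If $k=r-1$, put $\Gamma_r=\bigcup_a\overline{B(a,\rho_a)}$. Then (a) and (b) are clear, and (d) follows from \eqref{eq:surv} and \eqref{eq:vert}.

If $k\leq r-2$, the set $\{|z|=k+2\}\times S$ lies in the union of the interiors of the $Z_a$. Hence $I(u)\leq\max_a\max_{\partial'Z_a}u+c$. For $L'\in(L,2L)$, put
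$$\Gamma_{k+1}=\bigcup_a\{|\tilde w|=L',\ |w''-a''|\leq2\rho_a\}.$$
There is a constant $A$, depending on $h_{k+1}$ but not on $u$, such that $u+A|\tilde w|^2$ is psh in $\tilde w$ for $|\tilde w|<2L$ on each of these slices. Choose $L'$ with $A(L'^2-L^2)\leq1$. The maximum principle gives $\max_{\partial'Z_a}u\leq\max_{\Sigma_{k+1}}u+1$. Together with \eqref{eq:surv}, this proves (d). Property (a) holds because $L<L'<2L$. Property (b) holds because $L'>L$ and $\Gamma_{k+1}\subset\Gamma'$. The claim is proved.

\medskip

The last step is to {\bfseries attach the escape discs}. Write $h=h_r$. If $x\in\Sigma_r$, then $(x,h(x))\in Y\times\cQ_r$, so (c) gives an escape disc for this pair. Apply Lemma \ref{lem:tube} to it. Shrink the tube so that it misses the cells and so that $\partial\D\times B\subset\Omega_r$. As $x$ varies, the sets $\{|t|<\sigma\}\times B$ cover $\Sigma_r$.

Lemma \ref{lem:norm} gives new Cantor measures $\mu_j$ in these sets, with
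\begin{equation}\label{eq:norm2}
\max_{\Sigma_r}u\leq I(u)+1\qquad(u\in\cP(h)).
\end{equation}
Let $\sigma_j,g_j,\psi_j$ be the data of the tube carrying $\mu_j$. In that tube, let $S_j$ be the $y$-projection of $\operatorname{supp}\mu_j$, and let $K_j=\overline\D\times S_j$.

We may assume that the $K_j$ are pairwise disjoint. Indeed, $K_1\cup\dots\cup K_{j-1}$ has upper box dimension less than $5/2$. So the translations of $S_j$ in $\C^{n-1}$ for which $K_j$ meets this set have dimension less than $3<2n-2$, and we avoid them.

Let $\chi_j^\nu(y)\in[0,1]$ be cut-off functions equal to $1$ near $S_j$, with supports shrinking to $S_j$. Put
$$h^\nu=h+\sum_j\chi_j^\nu\,(g_j-h),\qquad K=\bigcup_j\{\sigma_j\leq|t|\leq1-\sigma_j\}\times S_j .$$
By Lemma \ref{lem:tube}(1), for large $\nu$ this is a smooth metric on $E$. It equals $g_j$ near $K_j$, and it equals $h$ outside neighbourhoods shrinking to $K$. In particular it is adapted to the cells of $\cZ_r$. The set $K$ satisfies $\cH^{2n-2}(K)=0$. It misses the supports of the $\mu_j$, and it misses the compact set $N=\bigcup_j\partial\D\times S_j\subset\Omega_r$.

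Suppose that $E$ is not RC-positive. By Proposition \ref{prop:dich} and Lemma \ref{lem:U}, there are $u_\nu\in\cU(h^\nu,\cZ_r)$. By Lemmas \ref{lem:leaf} and \ref{lem:tube}, the function $u_\nu+\psi_j$ is subharmonic on each disc of $K_j$. Therefore
$$I(u_\nu)\leq\max_Nu_\nu-G+1 .$$
Pass to a limit $u\in\cU(h,\cZ_r)$ by Lemma \ref{lem:limit}. Lemma \ref{lem:cantor}, the Hartogs lemma, (d) and \eqref{eq:norm2} give
$$I(u)\leq\sup_{\Omega_r}u-G+1\leq I(u)+C_r+2-G=I(u)-1 .$$
Since $I(u)$ is finite, this is a contradiction.
\end{proof}

\begin{cor}\label{cor:proj}
Let $X$ be projective of dimension $n\geq3$. Then the conditions {\rm(1)--(5)} listed in the Introduction are equivalent.
\end{cor}

\begin{proof}
An RC-positive metric induces a metric on $\cO_E(1)$ whose curvature is positive on the fibres and in one horizontal direction. So (1) implies (2), and (2) clearly implies (3).

Under (3), the curvature has at most $n-1$ non-positive eigenvalues on $\PP(E)$. The Andreotti--Grauert theorem \cite{AG} gives $H^n(\PP(E),\cO_E(k)\otimes\pi^*F)=0$ for $k\gg0$, where $\pi$ is the projection to $X$. This is (4).

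If $\cO_{E^*}(1)$ is pseudo-effective, all its positive powers have sections after twisting by a fixed sufficiently ample line bundle \cite{De}. So there is a line bundle $A$ on $X$ with $H^0(X,S^kE^*\otimes A)\neq0$ for $k\gg0$. By Serre duality, this contradicts (4) for $F=K_X\otimes A^{-1}$. Thus (4) implies (5). Finally, (5) implies (1) by Theorem \ref{thm:main}.
\end{proof}

\section{Examples, and the case of surfaces}\label{sec:surf}

\subsection{Examples}
In the following examples the good direction cannot be independent of the vector.

\begin{exa}
Let $X$ be a projective simply connected strict Calabi--Yau manifold, or a projective irreducible holomorphic symplectic manifold, of dimension at least three. Neither $T_X$ nor $\Omega^1_X$ is pseudo-effective \cite{HP}. So both are RC-positive.
\end{exa}

\begin{exa}
Let $X\subset\PP^{n+1}$ be a smooth hypersurface of degree at least three, with $n\geq3$. Then $T_X$ is not pseudo-effective \cite{HLS}. So $\Omega^1_X$ is RC-positive, even when $X$ is Fano.
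\end{exa}

Indeed, if one direction worked for all the vectors at each point, taking the trace would make the determinant RC-positive. By Proposition \ref{prop:easy}, this is impossible for a trivial line bundle, and for the canonical bundle of a Fano manifold.

\subsection{Surfaces}
We have not proved Conjecture \ref{conj} for $n=2$ and $r\geq2$. Our proof needs a third dimension for two reasons. The model of Example \ref{ex:model} occupies two directions, and the vertical discs need one more. Moreover, on a surface the families of discs are not removable, and in general they cannot be made disjoint. We do obtain the conjecture after one stabilization.

\begin{prop}
Let $E$ be a holomorphic vector bundle on a compact complex surface $X$. Then $E^*$ is not pseudo-effective if and only if the pull-back of $E$ to $X\times\PP^1$ is RC-positive.
\end{prop}

\begin{proof}
A psh function on $(E\setminus0)\times\PP^1$ is constant along $\PP^1$. By the criterion \eqref{eq:hom}, $E^*$ is pseudo-effective if and only if its pull-back is. Now apply Theorem \ref{thm:main}.
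\end{proof}

\appendix

\section{Two estimates}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:cantor}]
Splitting $\mu$ into small similar copies and rescaling, we may assume that $\mu=\mu_0^{\otimes n}$. We may also assume that the convergence holds near $\overline D^{\,n}$, where $D$ is an open disc containing $T$.

The mass which $\mu_0$ gives to a disc of radius $s$ is bounded by a constant times a positive power of $s$. So its logarithmic potential $g$ is continuous. Let $\mu_\eps$ be the convolution of $\mu_0$ with a radial mollifier. Its potential $g_\eps$ converges uniformly to $g$, and equals $g$ outside the $\eps$-neighbourhood of $T$. For $v$ subharmonic near $\overline D$,
$$\Big|\int v\,d\mu_\eps-\int v\,d\mu_0\Big|=\frac1{2\pi}\Big|\int(g_\eps-g)\,\Delta v\Big|\leq\delta(\eps)\|v\|_{L^1(D)},$$
with $\delta(\eps)\to0$. Near $T$ we also have $v\leq C\|v\|_{L^1(D)}$. It follows that $\int|v|\,d\mu_0$ and $\int|v|\,d\mu_\eps$ are bounded by $C\|v\|_{L^1(D)}$, uniformly in small $\eps$.

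Now let $u$ be psh. Replace the factors $\mu_0$ by $\mu_\eps$ one at a time, using the first estimate in that variable and the second in the other ones. We get
$$\Big|\int u\,d\mu_\eps^{\otimes n}-\int u\,d\mu_0^{\otimes n}\Big|\leq C\delta(\eps)\|u\|_{L^1(D^n)} .$$
Since $\mu_\eps^{\otimes n}$ has a smooth density, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tube}]
Let $H(t,y)$ be the matrix of $h$ in the frame $\Phi$. Let $\tau_0(t)$ be a smooth function equal to $1$ near $0$ and to $0$ for $|t|\geq1/2$. Put $\Lambda=\log(e^{-G\tau_0}H)$. On $\{y=0\}$, this Hermitian matrix is positive definite near $t=0$ and negative definite near $\partial\D$.

We take $g=e^{G\tau_0}M$, with $M=\exp(\tau\Lambda)$. The radial function $\tau(t)\in[0,1]$ depends on a small parameter $s$, as follows.
\begin{itemize}
\item For $|t|\leq1/2$, it is the function $\min(1,\max(0,s\log(s/|t|)))$, mollified at unit scale in the variable $\log|t|$.
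\item For $|t|\geq1/2$, it is the function of $d=1-|t|$ which equals $1$ for $d\leq2s^2$, equals $0$ for $d\geq s$, and is affine in between, mollified at scale $s^2$.
\end{itemize}
Since $\tau=1$ near $0$ and for $|t|$ near or above $1$, property (1) holds for small $\sigma$.

Work on $\{y=0\}$. We have $M^{-1}\partial_tM=(\partial_t\tau)\Lambda+F(t,\tau)$, where $F$ is smooth and independent of $s$. So the curvature of $M$ vanishes outside $\operatorname{supp}\tau$, and on $\operatorname{supp}\tau$ it equals
$$-\partial_{\bar t}(M^{-1}\partial_tM)=-\tau_{t\bar t}\,\Lambda+O(1+|\nabla\tau|).$$
The matrix $\Lambda$ commutes with $M$. Taking its sign into account, we get $\Theta_M(\xi)(\partial_t)\geq-m$, where $m=0$ outside $\operatorname{supp}\tau$ and, on $\operatorname{supp}\tau$,
$$m=C\big(1+|\nabla\tau|+(\tau_{t\bar t})^+\big)\ \text{ for }|t|\leq\tfrac12,\qquad m=C\big(1+|\nabla\tau|+(\tau_{t\bar t})^-\big)\ \text{ for }|t|\geq\tfrac12 .$$
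The constant $C$ does not depend on $s$.

We check that $\int_\D m\log(1/|t|)\,dA\to0$ as $s\to0$. In the inner part, the support lies in $\{|t|\leq3s\}$ and $|\nabla\tau|\leq s/|t|$. There $(\tau_{t\bar t})^+$ has mass $O(s)$ and is supported where $|t|$ is comparable to $s$. So the inner contribution is $O(s\log(1/s))$. In the outer part, the weight $\log(1/|t|)$ is $O(s)$ and $\int(1+|\nabla\tau|)\,dA=O(1)$. Up to a term $O(|\nabla\tau|)$, the function $(\tau_{t\bar t})^-$ has mass $O(1/s)$ and is supported in $\{d\leq3s^2\}$. So the outer contribution is $O(s)$.

Fix $s$ small. Choose a smooth function $\tilde m>m$ on $\overline\D$ with $\frac2\pi\int_\D\tilde m\log(1/|t|)\,dA<1$. Solve $(\psi_1)_{t\bar t}=\tilde m$ with $\psi_1=0$ on $\partial\D$. By Green's formula, $\psi_1(0)>-1$. Put $\psi=\psi_1+G\tau_0$. Then $e^{-\psi}g=e^{-\psi_1}M$ satisfies (2) on $\{y=0\}$, hence on $\overline\D\times B$ after shrinking $B$. Property (3) holds after decreasing $\sigma$.
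\end{proof}

\end{document}
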